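\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{prop}{PROPOSITION}[section]
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{cor}{COROLLARY}[section]
\newtheorem{assmpn}{Assumption}[section]
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\K}{\mathsf K}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title{Universal Large Deviations of the Current for Random Walks in a Space-Time Random Environment in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the current across a characteristic for nearest neighbor random walks in an i.i.d.\ space-time random environment, and for the corresponding random average process. For every nondegenerate law of the jump probabilities on $(0,1)$ we prove a large deviation principle with normalization $\sqrt n$ and compute the rate function. It depends on the law only through its mean and variance, and it is the function that Derrida and Gerschenfeld predicted from macroscopic fluctuation theory. The result covers the stationary state, which in general is not explicit, and step initial profiles. It can fail when the jump probabilities are allowed to equal $0$ or $1$.
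\end{abstract}

\section{Introduction}

Conservative systems in one dimension are sorted into universality classes by the flux $f$ in their hydrodynamic equation
\[
\partial_t\rho+\partial_xf(\rho)=0.
\]
When $f$ is linear, the net current seen up to time $n$ by an observer who follows a characteristic is expected to have Gaussian fluctuations of order $n^{1/4}$. This is known for independent random walks \cite{Sep,Kum}, for the random average process (RAP) \cite{FF,BRS}, for the symmetric simple exclusion process (SSEP) \cite{PS}, and for walks that share a space-time random environment \cite{JRS}.

Kumar \cite{Kum} also found the large deviations of this current for independent walks. In equilibrium at density $\rho$, with variance $\kappa_2$ per unit time, the current $Y_n$ satisfies
\begin{equation}\label{kumar}
\lim_{n\to\infty}\frac1{\sqrt n}\log Ee^{\lambda Y_n}=\rho\sqrt{\frac{\kappa_2}{2\pi}}\,(e^\lambda+e^{-\lambda}-2).
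\end{equation}
Does universality extend from the Gaussian limit to these events of probability $e^{-c\sqrt n}$? Macroscopic fluctuation theory \cite{MFT} suggests that it does. From that theory Derrida and Gerschenfeld \cite{DG2} derived one formula for all systems with constant diffusivity and quadratic mobility. To our knowledge it has been proved only for independent particles and for SSEP \cite{DG1,IMS}, both of which are exactly solvable.

In this paper we prove the formula for nearest neighbor walks in an i.i.d.\ space-time environment, and for the RAP with two-point averages. The weights may have any nondegenerate law on $(0,1)$. In equilibrium, \eqref{kumar} becomes
\[
\alpha\sqrt{\frac{\kappa_2}{2\pi}}\;\Li_{3/2}\Bigl(\frac\rho\alpha\Bigl(1+\frac\rho\alpha\Bigr)(e^\lambda+e^{-\lambda}-2)\Bigr),
\]
where $\Li_{3/2}$ is the polylogarithm and $\alpha$ is computed from two moments of the environment.

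For a general law these systems have no known integrable structure and no explicit invariant measure. A further difficulty is that the environment can gather a macroscopic amount of mass on a few sites at a cost of only $e^{-c\sqrt n}$. On such an event the whole law of the environment matters, and we must show that the event gives no advantage. When deterministic jumps are allowed it can give one, and the formula then fails.

Section \ref{sec:model} describes the model and states the results. Section \ref{sec:beta} solves the case of beta distributed weights. It uses the Bethe ansatz of Povolotsky \cite{Pov} and of Barraquand and Corwin \cite{BC}, and passes from nested contours to determinants as in \cite{BoC}. Section \ref{sec:apriori} shows that transporting mass quickly is expensive, by a discrete form of Moser's logarithmic estimate. Section \ref{sec:comp} is the core of the paper. There we compare a general environment with the beta environment of the same mean and variance. Lindeberg's replacement method works while the mass is spread out. The times of concentration are treated in blocks, and averaging over many block lengths makes their contribution negligible. Section \ref{sec:ld} deduces the large deviation principles.

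\section{Model and results}\label{sec:model}

\subsection{Random walks in a space-time random environment}

\begin{assmpn}\label{A1}
The variables $\{\omega_{t,x}:t,x\in\Z\}$ are i.i.d.\ copies of a nonconstant random variable $\omega$ with $P(0<\omega<1)=1$.
\end{assmpn}
Put
\[
v=E\omega,\qquad \mu=E[\omega(1-\omega)],\qquad \alpha=\frac{\mu}{\Var\omega}.
\]
Given the environment, a walk at site $x$ at time $t$ moves to $x+1$ with probability $\omega_{t,x}$ and otherwise stays at $x$. Let $P_x^\omega$ be the law of this walk $X_t$, started at $x$ at time $0$. A distribution of mass carried by the walk evolves by
\begin{equation}\label{flow}
\eta_{t+1}(x)=(1-\omega_{t,x})\eta_t(x)+\omega_{t,x-1}\eta_t(x-1).
\end{equation}
Equivalently, $\eta_t(x)=H_t(x)-H_t(x-1)$ are the increments of the RAP
\[
H_{t+1}(x)=(1-\omega_{t,x})H_t(x)+\omega_{t,x}H_t(x-1).
\]
The flux is $f(\rho)=v\rho$. For uniform $\omega$, \eqref{flow} is the Kipnis--Marchioro--Presutti (KMP) model \cite{KMP} with even and odd bonds updated alternately.

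Start \eqref{flow} from the constant $1$ at time $-T$, and let $\zeta^T(x)$ be the mass at $x$ at time $0$. This is a nonnegative martingale in $T$. We call its almost sure limit the \emph{stationary profile}. Its law is invariant for \eqref{flow}. For beta weights it consists of i.i.d.\ gamma variables \cite{KG,BRS}, but in general no formula for it is known.

\begin{assmpn}\label{A2}
The sequence $\{\zeta(x):x\in\Z\}$ is one of the following:
\begin{itemize}
\item[(S)] the stationary profile;
\item[(G)] i.i.d.\ gamma variables of shape $\alpha$ and mean $1$, independent of the environment.
\end{itemize}
For given $\rho_-,\rho_+>0$, the initial mass is $\eta_0(x)=\rho_-\zeta(x)$ for $x\le0$ and $\eta_0(x)=\rho_+\zeta(x)$ for $x>0$.
\end{assmpn}

Let $m=\lceil vn\rceil$ be the position at time $n$ of the characteristic from the origin. Put $u_n(x)=P_x^\omega(X_n>m)$ and
\[
W_n^-=\sum_{x\le0}\zeta(x)u_n(x),\qquad W_n^+=\sum_{x>0}\zeta(x)(1-u_n(x)).
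\]
The net mass that crosses the characteristic from left to right is
\[
J_n=\rho_-W_n^--\rho_+W_n^+=H_0(0)-H_n(m).
\]

For the particle system, place independent Poisson numbers of particles with means $\eta_0(x)$ on the sites, and let the particles move independently given the environment. Let $Y_n$ be their net left-to-right current across the characteristic. Given $\zeta$ and the environment, $Y_n$ is the difference of two independent Poisson variables with means $\rho_-W_n^-$ and $\rho_+W_n^+$. In case (S) with $\rho_-=\rho_+$ the particle system is in equilibrium \cite{JRS}.

\subsection{Large deviation results}

For $w<1$ let
\[
\Li_{3/2}(w)=-\frac1{\sqrt\pi}\int_{-\infty}^\infty\log(1-we^{-y^2})\,dy,
\]
which equals $\sum_{k\ge1}w^kk^{-3/2}$ when $|w|<1$. For $s=(s_-,s_+)$ define
\[
Z_n(s)=E\exp\{\alpha s_-W_n^-+\alpha s_+W_n^+\}.
\]

\begin{thm}\label{main}
Under Assumptions \ref{A1} and \ref{A2}, for all $s_-<1$ and $s_+<1$,
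\begin{equation}\label{limit}
\lim_{n\to\infty}\frac1{\sqrt n}\log Z_n(s)=\Psi(s):=\alpha\sqrt{\frac{v(1-v)}{2\pi}}\;\Li_{3/2}\bigl(1-(1-s_-)(1-s_+)\bigr).
\end{equation}
\end{thm}

Define
\[
\Lambda_J(\lambda)=\Psi\Bigl(\frac{\rho_-\lambda}\alpha,-\frac{\rho_+\lambda}\alpha\Bigr),\qquad
\Lambda_Y(\lambda)=\Psi\Bigl(\frac{\rho_-(e^\lambda-1)}\alpha,\frac{\rho_+(e^{-\lambda}-1)}\alpha\Bigr),
\]
each on the bounded open interval of $\lambda$ on which both arguments of $\Psi$ are less than $1$. With the suprema taken over these intervals, let
\[
I_J(x)=\sup_\lambda\{\lambda x-\Lambda_J(\lambda)\},\qquad I_Y(x)=\sup_\lambda\{\lambda x-\Lambda_Y(\lambda)\}.
\]

\begin{thm}\label{ldp}
Under Assumptions \ref{A1} and \ref{A2}, $n^{-1/2}J_n$ and $n^{-1/2}Y_n$ satisfy large deviation principles on $\R$ with normalization $\sqrt n$ and good, strictly convex rate functions $I_J$ and $I_Y$.
\end{thm}

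\begin{cor}\label{equil}
If $\rho_-=\rho_+=\rho$, then
\begin{align*}
\Lambda_J(\lambda)&=\alpha\sqrt{\frac{v(1-v)}{2\pi}}\,\Li_{3/2}\Bigl(\frac{\rho^2\lambda^2}{\alpha^2}\Bigr),\\
\Lambda_Y(\lambda)&=\alpha\sqrt{\frac{v(1-v)}{2\pi}}\,\Li_{3/2}\Bigl(\frac\rho\alpha\Bigl(1+\frac\rho\alpha\Bigr)(e^\lambda+e^{-\lambda}-2)\Bigr).
\end{align*}
As $|x|\to\infty$, $I_J(x)/|x|\to\alpha/\rho$ and $I_Y(x)/|x|\to\log(1+\alpha/\rho)$.
\end{cor}

As $\alpha\to\infty$ the environment becomes deterministic, and $\Lambda_Y$ tends to \eqref{kumar} with $\kappa_2=v(1-v)$. The rate function for \eqref{kumar} grows like $|x|\log|x|$, so any amount of randomness in the environment changes the tails. Formally setting $\alpha=-1$ in $\Lambda_Y$ gives the formula for SSEP.

The law of $\omega$ may put any amount of mass near $0$ and $1$. The exclusion of the endpoints themselves cannot be dropped.

\begin{prop}\label{sharp}
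Suppose that $\omega\in[0,1]$ is nonconstant and $0<P(\omega\in\{0,1\})<1$. In case (G) there are values of $\lambda$ in the domain of $\Lambda_J$ for which $Ee^{\lambda J_n}$ grows exponentially in $n$. The same holds for $\Lambda_Y$ and $Y_n$.
\end{prop}

For SSEP, a large deviation principle with a variational rate function is proved in \cite{SV}. The physics literature contains exact solutions of the equations of macroscopic fluctuation theory for SSEP \cite{MMS}, for the KMP model \cite{BSM}, for single-file systems including a RAP \cite{Gra}, and for diffusion in a random medium \cite{KLD}. The rigorous basis of that theory is delicate when the mobility grows quadratically \cite{BGL}, and in dimensions $d\ge2$ the KMP model has pathological trajectories of finite cost \cite{Hey}. Our proof does not pass through a macroscopic variational problem. It does not cover jumps of longer range, the KMP model in continuous time, or deterministic initial data.

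\section{The exact formula for beta weights}\label{sec:beta}

All the proofs use the following \emph{averaging process}. For $p:\Z\to\R$ write $\nabla p(x)=p(x+1)-p(x)$, and define
\begin{equation}\label{avg}
p_0=p,\qquad p_{t+1}(x)=p_t(x)+\omega_{t,x}\nabla p_t(x).
\end{equation}
Reversing the order of the rows of the environment shows that $u_n$ has the law of $p_n$ started from $p=\one\{x>m\}$. In case (G), integrating out the gamma variables gives $Z_n(s)=Ee^{F_s(p_n)}$, where
\begin{equation}\label{F}
F_s(p)=-\alpha\sum_{x\le0}\log\bigl(1-s_-p(x)\bigr)-\alpha\sum_{x>0}\log\bigl(1-s_+(1-p(x))\bigr).
\end{equation}

Let $a=\alpha v$ and $b=\alpha(1-v)$. Since $v(1-v)=(\alpha+1)\Var\omega$, the Beta$(a,b)$ law has the same mean and variance as $\omega$. Write $\hat E$ for expectation when the weights have this law, and put $\hat Z_n(s)=\hat Ee^{F_s(p_n)}$.

\begin{prop}\label{betaprop}
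For all $s_-,s_+<1$, $n^{-1/2}\log\hat Z_n(s)\to\Psi(s)$.
\end{prop}

We first reduce to $s_+=0$. We then compute all moments, and read the limit from the cumulants.

Let $y_0,y_1>0$ and substitute $\omega'=\omega y_1/((1-\omega)y_0+\omega y_1)$ in the beta integral. This shows that when the Beta$(a,b)$ law of $\omega$ is weighted by
\begin{equation}\label{tilt}
y_0^b\,y_1^a\,\bigl((1-\omega)y_0+\omega y_1\bigr)^{-\alpha},
\end{equation}
the variable $\omega'$ has the Beta$(a,b)$ law. In particular
\begin{equation}\label{betaid}
\hat E\bigl((1-\omega)y_0+\omega y_1\bigr)^{-\alpha}=y_0^{-b}y_1^{-a}.
\end{equation}

\begin{lemma}\label{mobius}
With $w=1-(1-s_-)(1-s_+)$, we have $\hat Z_n(s_-,s_+)=(1-s_+)^{an-\alpha m}\hat Z_n(w,0)$.
\end{lemma}

\begin{proof}
The positive function $y_t=1-s_+(1-p_t)$ solves \eqref{avg}. Row by row, weight the law of $\omega_{t,x}$ by \eqref{tilt} with arguments $y_t(x)$ and $y_t(x+1)$. Under the new measure the variables $\omega'_{t,x}$ are i.i.d.\ Beta$(a,b)$, and $q_t=p_t/y_t$ solves \eqref{avg} with these weights and with $q_0=p_0$.

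Far to the left $y_t=1-s_+$, and far to the right $y_t=1$. The weights therefore telescope, and the density of the new measure is
\[
\Delta=(1-s_+)^{-an}\prod_x\bigl(y_0(x)/y_n(x)\bigr)^\alpha .
\]
We have $1-s_-p_n=y_n(1-wq_n)/(1-s_+)$. Also $y_0=1-s_+$ on $x\le m$ and $y_0=1$ on $x>m$. Hence
\[
e^{F_s(p_n)}=\Delta\,(1-s_+)^{an-\alpha m}\prod_{x\le0}(1-wq_n(x))^{-\alpha}.
\]
Take expectations.
\end{proof}

Fix positively oriented simple contours $\mathcal C_1,\mathcal C_2,\dots$ in $\{\operatorname{Re}z>-a\}$ such that $\mathcal C_1$ encloses $0$, and $\mathcal C_j$ encloses $\mathcal C_i$ and $\mathcal C_i+1$ for $i<j$. Put
\[
d\Omega_k=\prod_{1\le i<j\le k}\frac{z_j-z_i}{z_j-z_i-1}\prod_{i=1}^k\frac{dz_i}{2\pi\mathrm i}\quad(z_i\in\mathcal C_i),\qquad
\mathcal M_k(\psi)=\int\prod_{i=1}^k\psi(z_i)\,d\Omega_k .
\]

\begin{lemma}\label{moments}
In case (G), $\hat E(\alpha W_n^-)^k=\mathcal M_k(f)$, where $f(z)=(z+a)^nz^{m-n}(z+\alpha)^{-m}$.
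\end{lemma}

\begin{proof}
Start \eqref{flow} from $\alpha\zeta(x)\one\{x\le0\}$ and let $h_t(x)=\sum_{y>-x}\eta_t(y)$. Then $h_t$ solves \eqref{avg} with weights $\omega_{t,-x}$, and $\alpha W_n^-=h_n(-m)$. We prove by induction on $t$ that for $x_1\le\dots\le x_k$,
\begin{equation}\label{bethe}
\hat E\prod_{i=1}^kh_t(x_i)=\int\prod_{i=1}^k\Bigl(1+\frac\alpha{z_i}\Bigr)^{x_i}\Bigl(1+\frac a{z_i}\Bigr)^t\,d\Omega_k .
\end{equation}

Let $t=0$. If $x_1\le0$ both sides vanish, the right side because there is no pole inside $\mathcal C_1$. If $x_1>0$ both sides equal $\prod_i(\alpha x_i+i-1)$. On the left this follows by successively size-biasing the gamma variables $h_0(x_1),h_0(x_2),\dots$. On the right, take residues at infinity in the order $z_k,\dots,z_1$.

In one time step the left side changes by an operation that acts separately on each maximal group of equal coordinates. In a group of size $c$, the last $j$ coordinates are raised by one with probability
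\[
\beta_j=\binom cj\frac{(a)_j(b)_{c-j}}{(\alpha)_c},\qquad\text{where }(a)_j=a(a+1)\cdots(a+j-1).
\]
Call the integration variables of this group $z_1,\dots,z_c$. We must show that the operation has the same effect on the integral as inserting $\prod_{r\le c}(1+a/z_r)$, whatever factors have been inserted for the other groups.

Let $B(\sigma_1,\dots,\sigma_c)$ be the integral with the extra factor $\prod_{r\le c}(1+(\sigma_r-r+1)/z_r)$. Exchanging $\sigma_r$ and $\sigma_{r+1}$ changes this factor by $z_{r+1}-z_r-1$ times a function symmetric in $z_r,z_{r+1}$. This cancels the pole at $z_{r+1}=z_r+1$, so the contour of $z_{r+1}$ can be shrunk to that of $z_r$. The integrand is then antisymmetric, and the change in $B$ is zero.

Thus $B$ is symmetric and affine in each variable, and so it is a linear combination of the functions $\prod_r(z+\sigma_r)$, $z\in\mathbb C$. The required identity is
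\[
B(a,\dots,a+c-1)=\sum_{j=0}^c\beta_j\,B(0,\dots,c-j-1,\ \alpha+c-j,\dots,\alpha+c-1).
\]
It therefore reduces to $(z+a)_c=\sum_j\beta_j(z)_{c-j}(z+\alpha+c-j)_j$. With $c-j$ as the summation index, this is the Pfaff--Saalsch\"utz formula
\[
{}_3F_2(-c,b,z;\,z+\alpha,1-a-c;\,1)=\frac{(z+a)_c(\alpha)_c}{(z+\alpha)_c(a)_c}.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{betaprop}]
Let $d=\alpha m-an\in[0,\alpha)$. By Lemma \ref{mobius} it suffices to treat $\hat Z_n(w,0)=\hat Ee^{w\alpha W_n^-}$ for $w<1$. This function is real analytic there, since $\alpha W_n^-$ is bounded by a gamma variable of scale $1$.

\emph{Step 1: the cumulants.} Regard functions of $z=-a+\mathrm iy$ as functions of $y\in\R$. Let $G$ be the operator on $L^2(\R)$ of convolution with $G(y)=(2\pi)^{-1}(1+\mathrm iy)^{-1}$. It is unitarily equivalent to multiplication by $e^{-x}\one\{x>0\}$, so $0\le G\le1$. For bounded $\psi$ put $\K_\psi=G^{1/2}\psi\,G^{1/2}$. The operator norm of $\K_\psi$ is at most $\|\psi\|_\infty$, and its trace norm is at most $\|\psi\|_1/2\pi$.

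Suppose that $\psi$ is rational, is $O(|z|^{-2})$ at infinity, and has no pole in $\{\operatorname{Re}z\ge-a\}$ other than $0$. Then $\mathcal C_k,\dots,\mathcal C_1$ can be opened, in this order, to the line $\operatorname{Re}z=-a$, traversed downward. The symmetrization of the product in $d\Omega_k$ is
\[
\prod_{i\ne j}\frac{z_j-z_i}{z_j-z_i-1}=\det\Bigl[\frac1{1+z_i-z_j}\Bigr].
\]
Here we used Cauchy's determinant and the fact that the symmetrization of $\prod_{i<j}(z_i-z_j-1)/(z_i-z_j)$ equals $1$, being a polynomial of degree zero. Hence
\[
\mathcal M_k(\psi)=(-1)^k\int_{\R^k}\det[G(y_i-y_j)]\prod_i\psi(y_i)\,dy .
\]
Expanding the determinant in cycles shows that the formal cumulants of the sequence $\mathcal M_k(\psi)$ are $-(k-1)!\Tr\K_\psi^k$.

Our $f$ does not decay, so we compare it with $h(z)=(z+a)/(z+a+d)$. On the line,
\[
f=(1-\mathrm ib/y)^{-m}(1+\mathrm ia/y)^{-(n-m)},\qquad h=(1-\mathrm id/y)^{-1}.
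\]
These are the characteristic functions, evaluated at $1/y$, of two random variables with the same mean $d$. The first is a sum of $n$ independent signed exponential variables, with total variance $abn+O(1)$. Therefore
\begin{equation}\label{fh}
|f|\le1,\qquad|h|\le1,\qquad|h-f|\le C\min(1,n/y^2).
\end{equation}

Apply the formula for the cumulants to $\psi=fr$ and $\psi=hr$, where $r=(1+\mathrm iy/R)^{-2}$. Since $hr$ has no pole inside $\mathcal C_1$, all $\mathcal M_k(hr)$ vanish, and so do all $\Tr\K_{hr}^k$. Subtract and let $R\to\infty$. The $k$th cumulant of $\alpha W_n^-$ is then $(k-1)!\,t_k$, where
\begin{equation}\label{tk}
t_k=\Tr(\K_h^k-\K_f^k)=\int_{\R^k}\Bigl[\prod_ih(y_i)-\prod_if(y_i)\Bigr]\prod_{i=1}^kG(y_i-y_{i+1})\,dy
\end{equation}
and $y_{k+1}=y_1$. The traces converge because $\K_{(h-f)r}\to\K_{h-f}$ in trace norm, while $\K_{fr}$, $\K_{hr}$ and their adjoints converge strongly. The integrals converge by \eqref{fh} and dominated convergence. Indeed $G(\cdot)\in L^q$ for every $q>1$, so by Young's inequality $\prod_i|G(y_i-y_{i+1})|$ has a finite integral over all variables but one.

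\emph{Step 2: limits of the cumulants.} The integral of $\prod_iG(y_i-y_{i+1})$ over all variables but one is $1/(2\pi k)$. If $y/\sqrt n\to x\neq0$, then $h\to1$ and $f\to e^{-ab/2x^2}$. Write the bracket in \eqref{tk} as a telescoping sum, each term of which has a factor $h-f$. Rescale the variable of that factor by $\sqrt n$, keeping the differences $y_i-y_j$ fixed. Dominated convergence gives
\begin{equation}\label{tklim}
\frac{t_k}{\sqrt n}\longrightarrow\frac1{2\pi k}\int_{-\infty}^\infty\bigl(1-e^{-kab/2x^2}\bigr)\,dx=\sqrt{\frac{ab}{2\pi k}}.
\end{equation}

\emph{Step 3: summing the series.} For small $w$,
\begin{equation}\label{resolvent}
\frac d{dw}\log\hat Z_n(w,0)=\sum_{k\ge1}t_kw^{k-1}=\Tr\bigl[(1-w\K_h)^{-1}\K_{h-f}(1-w\K_f)^{-1}\bigr].
\end{equation}
Fix a compact interval in $(-\infty,1)$ that contains $0$. We claim that both resolvents are bounded on it, uniformly in large $n$. For $w\ge0$ this holds because $\K_f$ and $\K_h$ are contractions. For $w<0$ it holds because $\operatorname{Re}h\ge0$ and $\inf_y\operatorname{Re}f\ge-o(1)$. To check the last bound, use $|f|\le(1+\min(a,b)^2/y^2)^{-n/2}$ for $|y|\le\epsilon\sqrt n$, and the central limit theorem for the other $y$.

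By the Neumann series the resolvents stay bounded on a complex neighborhood of the interval that does not depend on $n$. There the right side of \eqref{resolvent} is holomorphic, and it is $O(\sqrt n)$ by \eqref{fh}. By analyticity it equals the left side on the whole interval. Vitali's theorem, \eqref{tklim} and integration in $w$ now give
\[
n^{-1/2}\log\hat Z_n(w,0)\to\sqrt{ab/2\pi}\,\Li_{3/2}(w).\qedhere
\]
\end{proof}

\section{Exponential bounds for the displacement}\label{sec:apriori}

From now on $\omega$ has any law satisfying Assumption \ref{A1}. Let $p_t^y$ be the averaging process started from $\one\{x>y\}$. It increases in $x$ from $0$ to $1$. For an integer $L\ge1$ define the displacement
\[
D_y=\max_{0\le t\le L}\sum_x\bigl|p_t^y(x)-\one\{x+\lfloor vt\rfloor>y\}\bigr|.
\]

\begin{prop}\label{apriori}
For every $\theta>0$ there is $C<\infty$ such that $Ee^{\theta D_0}\le e^{C\sqrt L}$ for all $L\ge1$.
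\end{prop}

We need this for arbitrarily large $\theta$. The condition $P(0<\omega<1)=1$ enters through the next lemma.

\begin{lemma}\label{negmom}
For every $A>0$ there is $S\ge\log4$ such that, with $\kappa=A/S$,
\[
E\bigl((1-\omega)y_0+\omega y_1\bigr)^{-\kappa}\le y_0^{-\kappa(1-v)}y_1^{-\kappa v}\qquad\text{for all }y_0,y_1\in[e^{-S},1].
\]
\end{lemma}

\begin{proof}
Put $r=\log(y_1/y_0)\in[-S,S]$ and $U_r=\log(1-\omega+\omega e^r)$. Since $U_r$ lies between $0$ and $r$, we have $\kappa|U_r-EU_r|\le A$. Hence
\[
\log Ee^{-\kappa U_r}\le-\kappa EU_r+e^A\kappa^2\Var U_r .
\]
We need the right side to be at most $-\kappa vr$.

By strict concavity of the logarithm, $EU_r>vr$ for $r\ne0$. The ratio $\Var U_r/(EU_r-vr)$ is continuous for $r\ne0$. It is bounded near $0$, where the denominator is asymptotic to $\mu r^2/2$. Because $0<\omega<1$, the bounded variable $U_r/r$ tends to $1$ as $r\to\infty$ and to $0$ as $r\to-\infty$. So the ratio is $o(|r|)$ at infinity, and its supremum over $0<|r|\le S$ is less than $S/(Ae^A)$ for large $S$.
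\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{apriori}]
Write $p_t=p_t^0$ and $D^-=\max_{t\le L}\sum_{x+vt\le0}p_t(x)$. The function $1-p_t(1-x-t)$ solves \eqref{avg} with weights distributed as $1-\omega$. Let $D^+$ be the corresponding quantity for it, with $1-v$ in place of $v$. Then $D_0\le D^-+D^++1$. By the Schwarz inequality it suffices to bound $Ee^{\theta D^-}$.

Take $S$ and $\kappa$ from Lemma \ref{negmom} with $A=16(\theta+1)$, and put $\delta=e^{-S}$. Fix a smooth $\chi:\R\to[0,1]$ that is supported in $[\frac14,\frac34]$ and equals $1$ on $[\frac13,\frac23]$. Let $w$ be the least integer with $w\ge12$ and $w^2\ge16\|\chi''\|_\infty L$. For $i\ge0$ consider the strip
\[
\mathcal S_i=\{(t,x):0\le t\le L,\ -(i+1)w<x+vt\le-iw-1\}.
\]
Let $z_t(x)$ vanish off $\mathcal S_i$, equal $1$ on $\mathcal S_i$ at time $0$, and obey the recursion \eqref{avg} whenever $(t+1,x)\in\mathcal S_i$. Call the strip \emph{leaky} if $\max_xz_t(x)\le\delta$ for some $t\le L$. Different strips use different weights, so their indicators of being leaky are i.i.d.

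We first show that
\begin{equation}\label{leaky}
P(\mathcal S_i\text{ is leaky})\le e^{-(\theta+1)w}.
\end{equation}
Put $\phi_t=-\log(\delta+(1-\delta)z_t)\in[0,S]$ and $\chi_t(x)=\chi(i+1+(x+vt)/w)$. For $(t+1,x)\in\mathcal S_i$ write
\[
\phi_{t+1}(x)=(1-v)\phi_t(x)+v\phi_t(x+1)+\xi_x .
\]
Given the earlier rows, the $\xi_x$ are independent, and $Ee^{\kappa\xi_x}\le1$ by Lemma \ref{negmom}. By Jensen's inequality also $Ee^{\kappa\chi_{t+1}(x)\xi_x}\le1$. Taylor's formula gives
\[
|(1-v)\chi_{t+1}(x)+v\chi_{t+1}(x-1)-\chi_t(x)|\le\|\chi''\|_\infty/w^2,
\]
and the left side is nonzero on at most $w$ sites. Therefore
\[
\exp\Bigl\{\kappa\sum_x\chi_t(x)\phi_t(x)-\kappa tS\|\chi''\|_\infty/w\Bigr\}
\]
is a supermartingale that starts at $1$. If $\max_xz_t(x)\le\delta$, then $\phi_t\ge S/2$ everywhere. The exponent is then at least $\kappa Sw/8-\kappa Sw/16=(\theta+1)w$. The maximal inequality gives \eqref{leaky}.

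Now let $m_i=\sup\{p_t(x):t\le L,\ x+vt\le-iw\}$. Induction on $t$ shows that $p_t\le m_i(1-z_t)$ on $\mathcal S_i$. If $\mathcal S_i$ is not leaky, then at each time it contains a site where $p_t\le(1-\delta)m_i$. Since $p_t$ is increasing, $m_{i+1}\le(1-\delta)m_i$ in this case. Consequently
\[
D^-\le w\sum_{i\ge0}m_i\le w\sum_{j\ge0}(1-\delta)^j\tau_j,
\]
where the $\tau_j\ge1$ are the i.i.d.\ geometric waiting times for successive strips that are not leaky. By \eqref{leaky}, $Ee^{\theta w\tau_j}\le2e^{\theta w}$. Independence and Jensen's inequality give $Ee^{\theta D^-}\le(2e^{\theta w})^{1/\delta}$, and $w\le C\sqrt L$.
\end{proof}

For a function $p$ whose gradient has finite support, define
\[
\En(p)=\sum_x|\nabla p(x)|^2,\qquad D(p)=\sum_y|\nabla p(y)|\,D_y .
\]
We call $\En(p)$ the energy. By linearity $p_t=p(-\infty)+\sum_y\nabla p(y)p_t^y$. Hence $\|\nabla p_t\|_1$ is nonincreasing in $t$, and
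\begin{equation}\label{disp}
\|p_t-p(\cdot+\lfloor vt\rfloor)\|_1\le D(p),\qquad t\le L.
\end{equation}

\begin{cor}\label{blockmom}
For all $M,\theta>0$ there is $C<\infty$ such that for all $L\ge1$ and all $p$ with $\|\nabla p\|_1\le M$,
\[
E\exp\Bigl\{\theta D(p)+\frac{\mu^2}{32M^2}\sum_{t<L}\En(p_t)\Bigr\}\le e^{C\sqrt L}.
\]
\end{cor}

\begin{proof}
We have $\En(p_t)\le M\sum_y|\nabla p(y)|\,\En(p_t^y)$. By Jensen's inequality and shift invariance, we may therefore take $p=\one\{x>0\}$ and $M=1$.

Let $q_t=p_t(1-p_t)$. The increment of $\sum_xq_t(x)$ in one step is the sum over $x$ of
\[
(\omega_{t,x}-v)\nabla q_t(x)+\omega_{t,x}(1-\omega_{t,x})|\nabla p_t(x)|^2 .
\]
Given the past, these terms are independent, have means $\mu|\nabla p_t(x)|^2$, and are bounded in absolute value by $2|\nabla p_t(x)|$. Hoeffding's lemma gives
\[
E\exp\Bigl\{-\frac\mu4\sum_xq_L(x)+\frac{\mu^2}8\sum_{t<L}\En(p_t)\Bigr\}\le1.
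\]
Since $\sum_xq_L(x)\le D_0$, the Schwarz inequality and Proposition \ref{apriori} finish the proof.
\end{proof}

\section{Comparison and completion of the proof of Theorem \ref{main}}\label{sec:comp}

Fix a compact interval $\mathcal I$, points $p_-,p_+\in\mathcal I$ and a number $M>0$. Let $\mathcal P$ be the set of functions $p:\Z\to\mathcal I$ with $\|\nabla p\|_1\le M$ that equal $p_-$ far to the left and $p_+$ far to the right. The averaging process preserves $\mathcal P$.

Fix also a compact convex set $\mathcal G$ of affine functions that are strictly positive on $\mathcal I$. Let $(g_x)_{x\in\Z}$ be any sequence in $\mathcal G$ with $g_x(p_-)=1$ far to the left and $g_x(p_+)=1$ far to the right. For $p\in\mathcal P$ define
\[
V_0(p)=-\alpha\sum_x\log g_x(p(x)),\qquad V_t(p)=\log\hat Ee^{V_0(p_t)} .
\]
With $\bar p=(p_-+p_+)/2$ and a constant $k$ chosen below, let
\[
\varphi(y)=\cosh\bigl(k(y-\bar p)\bigr)-\cosh\bigl(k(p_+-\bar p)\bigr),\qquad\Phi(p)=\sum_x\varphi(p(x)).
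\]
The sums defining $V_0$ and $\Phi$ are finite. In this section constants may depend on the law of $\omega$ and on $\mathcal I,p_\pm,M,\mathcal G$. They do not depend on $(g_x)$, on $p$ or on time.

\begin{prop}\label{comp}
There is $k$ with the following property. For every sufficiently small $\epsilon>0$ there is $C_\epsilon<\infty$ such that for all $T\ge0$ and $p\in\mathcal P$,
\begin{align}
\log Ee^{V_0(p_T)+\epsilon\Phi(p_T)}&\le V_T(p)+\epsilon\Phi(p)+C_\epsilon,\label{upper}\\
\log Ee^{V_0(p_T)-\epsilon\Phi(p_T)}&\ge V_T(p)-\epsilon\Phi(p)-C_\epsilon.\label{lower}
\end{align}
\end{prop}

The function $\Phi$ decreases at a rate proportional to the energy. The proof shows that $\epsilon$ times this decrease pays for all the errors made in replacing $\omega$ by beta weights.

\subsection{One step of the process}

\begin{lemma}\label{onestep}
There is $K\ge1$ such that the following hold for all $t\ge0$ and $p,q\in\mathcal P$.
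\begin{itemize}
\item[(a)] $|V_t(p)-V_t(q)|\le K\|p-q\|_1$.
\item[(b)] $\bigl|\log Ee^{V_t(p_1)}-V_{t+1}(p)\bigr|\le K\sum_x|\nabla p(x)|^3$.
\item[(c)] Let $Q_{t,p}$ be the law of one row of weights whose density relative to $P$ is proportional to $e^{V_t(p_1)}$. Then $Q_{t,p}$ is a mixture of product measures, and in each of them the density at site $x$ differs from $1$ by at most $K|\nabla p(x)|$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $g_x$ is affine, \eqref{betaid} and a regrouping of the factors give
\[
\hat E\prod_xg_x(p_1(x))^{-\alpha}=\prod_xg_x(p(x))^{-b}\,g_{x-1}(p(x))^{-a}.
\]
By \eqref{betaid} again, the right side is the mean of $\prod_x\tilde g_x(p(x))^{-\alpha}$, where $\tilde g_x=(1-\tilde\omega_x)g_x+\tilde\omega_xg_{x-1}\in\mathcal G$ and the $\tilde\omega_x$ are new beta variables. (This self-duality is a relative of the hidden temperature representation of the KMP model \cite{DFG}.) By iteration, $e^{V_t}$ is a mixture of functions of the same form as $e^{V_0}$.

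We have $e^{V_{t+1}(p)}=\hat Ee^{V_t(p_1)}$, and all three claims are preserved under mixing. So it suffices to prove them for $t=0$. Parts (a) and (c) hold because the functions $\log g$, $g\in\mathcal G$, are uniformly Lipschitz on $\mathcal I$. For (b), expand $g_x(p(x)+\omega\nabla p(x))^{-\alpha}$ to second order in $\nabla p(x)$. The two laws of $\omega$ have the same first two moments. So the two expectations, which are bounded away from zero, differ by at most $C|\nabla p(x)|^3$.
\end{proof}

Fix $k$ with $k\ge4K/\mu$ and $\mu k^2\ge16$.

\begin{lemma}\label{dissip}
For every $p\in\mathcal P$, $E\Phi(p_1)\le\Phi(p)-\En(p)$. Moreover, there is $\delta_1\in(0,1)$ such that if $\|\nabla p\|_\infty\le\delta_1$ and $0<\epsilon\le\delta_1$, then
\begin{equation}\label{diss}
E^{Q_{t,p}}e^{\epsilon\Phi(p_1)}\le e^{\epsilon\Phi(p)-2\epsilon\En(p)},\qquad E^{Q_{t,p}}\Phi(p_1)\le\Phi(p)-\En(p).
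\end{equation}
\end{lemma}

\begin{proof}
Since $\varphi(p_\pm)=0$, we have $\Phi(p_1)-\Phi(p)=\sum_x\Delta_x$, where
\[
\Delta_x=\varphi(y+\omega\xi)-(1-v)\varphi(y)-v\varphi(y+\xi),\qquad y=p(x),\quad\xi=\nabla p(x),\quad\omega=\omega_{0,x}.
\]
The bound $\varphi''\ge k^2$ gives $E\Delta_x\le-\mu k^2\xi^2/2$, which proves the first claim.

By Taylor's formula,
\[
\Delta_x=(\omega-v)\varphi'(y)\xi+\tfrac12(\omega^2-v)\varphi''(y)\xi^2+O(|\xi|^3).
\]
Under a density within $K|\xi|$ of $1$, the mean of $\Delta_x$ is therefore at most
\[
\Bigl(K|\varphi'(y)|-\frac\mu2\varphi''(y)\Bigr)\xi^2+C|\xi|^3\le-4\xi^2+C|\xi|^3 ,
\]
where we used $|\varphi'|\le\varphi''/k$. Also $|\Delta_x|\le C|\xi|$. By Hoeffding's lemma the mean of $e^{\epsilon\Delta_x}$ is at most $e^{-2\epsilon\xi^2}$ when $|\xi|$ and $\epsilon$ are small. Lemma \ref{onestep}(c) now gives the first inequality in \eqref{diss}, and Jensen's inequality gives the second.
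\end{proof}

Let $K'\ge K$ be a Lipschitz constant of $\varphi$ on $\mathcal I$. Since $\Phi$ is shift invariant, \eqref{disp} gives
\begin{equation}\label{Philip}
|\Phi(p_L)-\Phi(p)|\le K'D(p).
\end{equation}
For the rest of the proof of Proposition \ref{comp}, fix
\[
0<\epsilon\le\min\{\delta_1,\ \mu^2/(32M^2)\},\qquad\delta=\epsilon/(2K).
\]
Call $p$ \emph{smooth} if $\|\nabla p\|_\infty\le\delta$, and \emph{rough} otherwise. For smooth $p$, the error in Lemma \ref{onestep}(b) is at most $\epsilon\En(p)/2$.

\subsection{Blocks of time}

Given an integer $\ell\ge1$, partition $[0,T)$ as follows, beginning at $t=0$. If $p_t$ is smooth, the next piece is the single step $[t,t+1)$. If $p_t$ is rough, the next piece is the \emph{block} $[t,t+L)$ with $L=\min(\ell^2,T-t)$. The endpoints of the pieces are stopping times, and every rough time lies in a block.

The displacement $D$ of a block is the variable $D(p_t)$, computed from the $L$ rows of weights in the block. Given $R\ge1$, call the block \emph{calm} if $D\le R\ell$. Let $\nu_\ell$ be the number of calm blocks.

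Each calm block will cause an error of order $\ell$. At a single scale $\ell$, the total error can be comparable to the total energy. The next lemma shows that this cannot happen at many scales at once.

\begin{lemma}\label{scales}
For all $R\ge1$ and $\gamma>0$ there are $N$ and $C$, depending only on $R,\gamma,\delta,M$, such that in every environment
\[
\frac1N\sum_{j=1}^N2^j\nu_{2^j}\le\gamma\sum_{t<T}\En(p_t)+C.
\]
\end{lemma}

\begin{proof}
Fix $\ell$. At most one block is shorter than $\ell^2$. There are at most $4M/\delta$ blocks during which $\|\nabla p_t\|_1$ falls by more than $\delta/4$. Consider any other calm block, and relabel time so that it starts at $0$ from $p$.

Choose $y$ with $|\nabla p(y)|>\delta$. Then $D_y\le R\ell/\delta$. The gradient $\nabla p^y_t$ is a probability vector, and
\[
\sum_x\bigl|x-y+\lfloor vt\rfloor\bigr|\,\nabla p_t^y(x)\le D_y,\qquad t\le\ell^2 .
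\]
So it gives mass at least $1/2$ to an interval $U_t$ of at most $5R\ell/\delta$ sites. The vector $\pi_t=\sum_z|\nabla p(z)|\,\nabla p_t^z$ dominates $|\nabla p_t|$ and has total mass $\|\nabla p\|_1$. Hence
\[
\sum_{x\in U_t}|\nabla p_t(x)|\ge\sum_{x\in U_t}\pi_t(x)-\bigl(\|\nabla p\|_1-\|\nabla p_t\|_1\bigr)\ge\frac\delta4 .
\]
By the Schwarz inequality, $\En(p_t)\ge\sigma/\ell$ at all $\ell^2$ times of the block, where $\sigma=\delta^3/(80R)$. Thus
\[
\ell\nu_\ell\le\sum_{t<T}\frac1\ell\one\{\En(p_t)\ge\sigma/\ell\}+\Bigl(\frac{4M}\delta+1\Bigr)\ell .
\]
For any $x\ge0$ we have $\sum_j2^{-j}\one\{x\ge\sigma2^{-j}\}\le2x/\sigma$. Sum over $\ell=2,4,\dots,2^N$ and take $N\ge2/(\sigma\gamma)$.
\end{proof}

\subsection{Verifying the upper bound}

Put $V_t^+=V_t+\epsilon\Phi$. If $p$ is smooth, Lemma \ref{onestep}(b) and \eqref{diss} give
\begin{equation}\label{smoothstep}
E\exp\bigl\{V^+_{t}(p_1)-V^+_{t+1}(p)+\epsilon\En(p)\bigr\}\le1.
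\end{equation}

Now consider a block of length $L\le\ell^2$ that starts from $p$. Corollary \ref{blockmom} applies to beta weights and gives $\hat ED(p)\le C\ell$. By Jensen's inequality, Lemma \ref{onestep}(a) and \eqref{disp},
\[
V_{t+L}(p)\ge\hat EV_t(p_L)\ge V_t\bigl(p(\cdot+\lfloor vL\rfloor)\bigr)-C\ell .
\]
Using \eqref{disp} again, together with \eqref{Philip}, we obtain in every environment
\[
\Xi:=V_t^+(p_L)-V^+_{t+L}(p)+\epsilon\sum_{r<L}\En(p_r)\le2K'D+C\ell+\epsilon\sum_{r<L}\En(p_r).
\]
By Corollary \ref{blockmom}, $Ee^{\Xi+D}\le e^{C_1\ell}$, where $C_1>0$ does not depend on $\ell$. Choose $R=C_1+1$. Splitting according to whether the block is calm,
\begin{equation}\label{roughstep}
E\exp\bigl\{\Xi-R\ell\,\one\{D\le R\ell\}\bigr\}\le e^{-R\ell}Ee^{\Xi}+e^{-R\ell}Ee^{\Xi+D}\le2e^{-\ell}\le1.
\end{equation}

Apply \eqref{smoothstep} and \eqref{roughstep} along the partition of $[0,T)$. By the strong Markov property, for every $\ell$,
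\[
E\exp\Bigl\{V_0^+(p_T)+\epsilon\sum_{t<T}\En(p_t)-R\ell\nu_\ell\Bigr\}\le e^{V_T^+(p)} .
\]
By H\"older's inequality, the same bound holds with $\ell\nu_\ell$ replaced by its average over $\ell=2,4,\dots,2^N$. Lemma \ref{scales} with $\gamma=\epsilon/R$ now gives \eqref{upper}.

\subsection{Verifying the lower bound}

Define a law $Q$ on the environment row by row. Row $t$ has law $Q_{T-t-1,p_t}$ if $p_t$ is smooth, and its original law if $p_t$ is rough. Let $\mathcal H_t$ be the relative entropy of this conditional law with respect to $P$. By Lemma \ref{onestep}(c), convexity of entropy and Lemma \ref{dissip}, at every step
\begin{equation}\label{Qstep}
\mathcal H_t\le K^2\En(p_t),\qquad E^Q[\Phi(p_{t+1})\mid p_t]\le\Phi(p_t)-\En(p_t).
\end{equation}
We also have
\[
E^Q[V_{T-t-1}(p_{t+1})\mid p_t]-\mathcal H_t\ge V_{T-t}(p_t)-\frac\epsilon2\En(p_t)-2KM\,\one\{p_t\text{ is rough}\}.
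\]
At a smooth time the left side equals $\log E[e^{V_{T-t-1}(p_{t+1})}\mid p_t]$, and we use Lemma \ref{onestep}(b). At a rough time we use Lemma \ref{onestep}(a), and the fact that one step moves $p$ by at most $M$ in $\ell^1$ for any weights.

Let $n_*$ be the number of rough times in $[0,T)$. The entropy inequality and summation over $t$ give
\begin{equation}\label{gibbs}
\log Ee^{V_0(p_T)-\epsilon\Phi(p_T)}\ge V_T(p)-\epsilon\Phi(p)+\frac\epsilon2E^Q\sum_{t<T}\En(p_t)-2KM\,E^Qn_* .
\end{equation}

It remains to bound $E^Qn_*$. Fix $\ell$, condition on the past at the start of a block, and let $\Sigma$ be the sum of $\En(p_t)$ over the block. By \eqref{Qstep} and \eqref{Philip}, $E^Q\Sigma\le K'E^QD$. The entropy inequality, Corollary \ref{blockmom} and \eqref{Qstep} give, for any $\theta>0$,
\[
\theta E^QD\le K^2E^Q\Sigma+C_\theta\ell .
\]
The variable $D$ is bounded. Taking $\theta=K^2K'+1$, we find
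\[
E^QD\le C_2\ell,\qquad E^Q\Sigma\le K'C_2\ell,
\]
where $C_2\ge1$ does not depend on $\ell$.

This time choose $R=2C_2$. The block is then calm with conditional probability at least $1/2$. A rough time has energy greater than $\delta^2$, so the conditional mean number of rough times in the block is at most $K'C_2\ell/\delta^2$. Summing over the blocks,
\[
E^Qn_*\le2K'C_2\delta^{-2}\,E^Q[\ell\nu_\ell]\qquad\text{for every }\ell .
\]
The measure $Q$ does not depend on $\ell$, so we may average over $\ell=2,4,\dots,2^N$. Lemma \ref{scales}, with $\gamma$ small enough, gives
\[
2KM\,E^Qn_*\le\frac\epsilon2E^Q\sum_{t<T}\En(p_t)+C_\epsilon .
\]
With \eqref{gibbs} this proves \eqref{lower}, and with it Proposition \ref{comp}. \qed

\subsection{The stationary profile and the limit}

The constants in Proposition \ref{comp} do not depend on $T$. This allows us to treat the stationary profile by letting $T\to\infty$.

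\begin{lemma}\label{static}
Let $\zeta$ be the stationary profile, let $\mathcal I\subset(-\infty,1)$ be a compact interval, and let $M,\epsilon>0$. There is $C_\epsilon<\infty$ such that for every finitely supported $p:\Z\to\mathcal I$ with $\|\nabla p\|_1\le M$,
\[
\Bigl|\log Ee^{\alpha\sum_xp(x)\zeta(x)}+\alpha\sum_x\log(1-p(x))\Bigr|\le\epsilon\|p\|_2^2+C_\epsilon .
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{comp} with $p_\pm=0$ and $g_x(y)=1-y$. By \eqref{betaid}, $V_T=V_0$ for all $T$. Also $0\le\Phi(p)\le C\|p\|_2^2$. After a change of $\epsilon$,
\begin{equation}\label{unifT}
\bigl|\log Ee^{V_0(p_T)}-V_0(p)\bigr|\le\epsilon\|p\|_2^2+C_\epsilon\qquad\text{for all }T.
\end{equation}
For $r>1$ close to $1$, convexity gives $rV_0(p_T)\le V_0(rp_T)$. So \eqref{unifT}, applied to $rp$, shows that the variables $e^{V_0(p_T)}$ are uniformly integrable.

Run \eqref{avg} with the rows $\omega_{-1,\cdot},\omega_{-2,\cdot},\dots$ in this order. Then $\sum_xp_T(x)=\sum_xp(x)\zeta^T(x)$, and therefore
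\[
\Bigl|V_0(p_T)-\alpha\sum_xp(x)\zeta^T(x)\Bigr|\le C\|p_T\|_2^2\le C\|p_T\|_1\|p_T\|_\infty .
\]
The right side tends to $0$ in probability. Indeed, $E\|p_T\|_1\le\|p\|_1$, and the identity
\[
E\|p_{t+1}\|_2^2=E\|p_t\|_2^2-\mu E\En(p_t)
\]
shows that $E\En(p_T)\to0$. Hence $\|p_T\|_\infty^2\le2\|p_T\|_2\,\En(p_T)^{1/2}\to0$ in probability. Now let $T\to\infty$ in \eqref{unifT}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $p=\one\{x>m\}$ and $d_n=\|p_n-\one\{x>0\}\|_1$. In case (S), $\zeta$ is independent of $u_n$. Condition on $u_n$ and apply Lemma \ref{static} to
\[
s_-u_n(x)\one\{x\le0\}+s_+(1-u_n(x))\one\{x>0\}.
\]
This function has total variation at most $2|s_-|+2|s_+|$, and its values lie in a fixed compact subset of $(-\infty,1)$. We obtain, for every $\epsilon>0$,
\begin{equation}\label{sandwich}
e^{-C_\epsilon}Ee^{F_s(p_n)-\epsilon d_n}\le Z_n(s)\le e^{C_\epsilon}Ee^{F_s(p_n)+\epsilon d_n}.
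\end{equation}
In case (G) this holds trivially.

Now apply Proposition \ref{comp} with $\mathcal I=[0,1]$, $p_-=0$, $p_+=1$ and $M=1$. Let $\mathcal G$ be the convex hull of the functions $1-s'_-y$ and $1-s'_+(1-y)$, for $s'$ in a small closed neighborhood of $s$. By \eqref{F}, each $F_{s'}$ is of the form $V_0$. Here $\Phi(p)=0$ and $|\Phi(p_n)|\le Cd_n$.

Write $s+\tau=(s_-+\tau,s_++\tau)$. For small $|\tau|$, the derivative of $F_{s+\tau}(p_n)$ in $\tau$ is at least a positive constant times $d_n$. So there is $C_3$ such that for all small $\epsilon$,
\begin{align*}
F_s(p_n)+\epsilon d_n&\le F_{s+C_3\epsilon}(p_n)+\epsilon\Phi(p_n),\\
F_s(p_n)-\epsilon d_n&\ge F_{s-C_3\epsilon}(p_n)-\epsilon\Phi(p_n).
\end{align*}
Combining these with \eqref{sandwich}, \eqref{upper} and \eqref{lower} gives, for all $n$,
\[
\log\hat Z_n(s-C_3\epsilon)-C_\epsilon\le\log Z_n(s)\le\log\hat Z_n(s+C_3\epsilon)+C_\epsilon .
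\]
Divide by $\sqrt n$ and use Proposition \ref{betaprop}. Since $\Psi$ is continuous, letting $\epsilon\to0$ proves \eqref{limit}.
\end{proof}

\section{Proof of the large deviation results}\label{sec:ld}

\begin{proof}[\bf Proof of Theorem \ref{ldp} and Corollary \ref{equil}]
By the definition of $J_n$ and the conditional Poisson representation of $Y_n$,
\[
Ee^{\lambda J_n}=Z_n\Bigl(\frac{\rho_-\lambda}\alpha,-\frac{\rho_+\lambda}\alpha\Bigr),\qquad
Ee^{\lambda Y_n}=Z_n\Bigl(\frac{\rho_-(e^\lambda-1)}\alpha,\frac{\rho_+(e^{-\lambda}-1)}\alpha\Bigr).
\]
Let $\Lambda$ be $\Lambda_J$ or $\Lambda_Y$, with domain $(\lambda_-,\lambda_+)\ni0$. By Theorem \ref{main}, $\Lambda$ is the limiting logarithmic moment generating function on this interval. It is therefore convex, and it is real analytic.

As $\lambda\uparrow\lambda_+$, the argument of the polylogarithm tends to $1$ and its derivative has a positive limit. Since $\Li_{3/2}'(w)\to\infty$ as $w\uparrow1$, we get $\Lambda'(\lambda)\to\infty$. In the same way $\Lambda'(\lambda)\to-\infty$ as $\lambda\downarrow\lambda_-$. So $\Lambda'$ is an increasing bijection from $(\lambda_-,\lambda_+)$ onto $\R$. The convex dual $I$ is finite and strictly convex, and $I(x)/x\to\lambda_\pm$ as $x\to\pm\infty$. In particular its level sets are compact.

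The proof of the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} now applies, using only values of $\lambda$ inside the interval. Chebyshev's inequality gives the upper bound on half-lines, and hence on closed sets. For the lower bound at $x=\Lambda'(\lambda)$, tilt the law exponentially with parameter $\lambda$. Differentiability of $\Lambda$ at $\lambda$ implies that the scaled current converges to $x$ in probability under the tilted laws, and this gives the lower bound.

Corollary \ref{equil} follows by substitution. The endpoints are $\lambda_\pm=\pm\alpha/\rho$ for $J_n$ and $\lambda_\pm=\pm\log(1+\alpha/\rho)$ for $Y_n$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{sharp}]
Start \eqref{avg} from $\one\{x>m\}$. A step function moves one site to the left if the weight at its jump is $1$, and stays in place if that weight is $0$. Restrict $Z_n(s)=Ee^{F_s(p_n)}$ to the event that the same alternative occurs $n$ times. This gives
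\[
Z_n(s)\ge P(\omega=1)^n(1-s_-)^{-\alpha(n-m)},\qquad Z_n(s)\ge P(\omega=0)^n(1-s_+)^{-\alpha m}.
\]
If $P(\omega=1)>0$, the first bound grows exponentially once $s_-$ is close to $1$, that is, once $\lambda$ is close to $\lambda_+$. If $P(\omega=0)>0$, the second bound does so for $\lambda$ close to $\lambda_-$.
\end{proof}

\end{document}
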